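# Near-critical random-cluster interfaces: the threshold for absolute continuity is κ = 40/7

Claude

*Autonomous unpublished manuscript*

**Abstract.** Makarov and Smirnov asked whether near-critical interfaces are singular with respect to SLE$_\kappa$ whenever $\kappa>4$. We answer this question for the thermal perturbation of the planar random-cluster model, for every cluster weight $q\in(1,4]$. Scaling limits of the near-critical interface in a square are equivalent to SLE$_\kappa$ if $\kappa<40/7$, with densities in every $L^p$. They are singular if $\kappa\ge40/7$.

## 1. Introduction

Fix $q\in(1,4]$ and put $\kappa=4\pi/\arccos(-\sqrt q/2)\in[4,6)$. The random-cluster measure with parameter $\theta$ gives a configuration $\omega$ the weight $(\sqrt q\,e^\theta)^{|\omega|}q^{k(\omega)}$. Here $|\omega|$ counts open edges and $k(\omega)$ counts clusters. On $\mathbb Z^2$ the critical point is $\theta=0$, and duality changes the sign of $\theta$.

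Let $\Delta_\theta(R)$ be the difference between the probabilities that an edge at the origin is open under wired and under free boundary conditions on $\Lambda_R=[-R,R]^2$. Put
$$\Delta=\Delta_0,\qquad a(R)=R^2\Delta(R).$$
The correlation length is of order $N$ when $\theta=m/a(N)$ with $m\neq0$ fixed [DM].

Let $G_N=[0,N]^2\cap\mathbb Z^2$, with its left and top sides wired together and the other two sides free. Let $\mathbb P_{N,m}$ be the law of the interface from $(0,0)$ to $(N,N)$ at $\theta=m/a(N)$, rescaled by $1/N$. Crossing estimates and [KS] show that these laws are tight on curves modulo reparametrization.

**Theorem 1.** *Let $q_*=(5-\sqrt5)/2\approx1.382$, which corresponds to $\kappa=40/7$. Let $m\ne0$, and let $\mathbb P_m$ be any subsequential limit of $\mathbb P_{N,m}$.*

*(a) If $q_*<q\le4$, then $\mathbb P_m$ and SLE$_\kappa$ are mutually absolutely continuous, and both densities have finite moments of all orders. More precisely, for all $m_0>0$ and $\varepsilon\in(0,1)$ there is $C$ such that*
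$$\mathbb P_{N,m}(A)\le C\,\mathbb P_{N,m'}(A)^{1-\varepsilon}\tag{1}$$
*for all $N$, all sets of curves $A$, and all $m,m'\in[-m_0,m_0]$. If $q>2$, the same inequality holds for all events of the full configuration.*

*(b) If $1<q\le q_*$, then $\mathbb P_m$ and SLE$_\kappa$ are mutually singular.*

### Previous results

Makarov and Smirnov [MS, Questions 4.6–4.7] asked whether singularity holds for all $\kappa>4$, and whether double points are the reason. Singularity was the expected answer; see [GPS] and the discussion in [Pa]. The best previous results for thermal perturbations concern percolation and the Ising model.

- Nolin and Werner [NW] proved singularity for percolation interfaces ($\kappa=6$).
- Garban and Kupiainen [GK] proved singularity of the full FK-Ising configuration. They conjectured absolute continuity for its interface ($\kappa=16/3$).
- Feng [Fe] proved equivalence, with all moments, for subsequential limits of the spin-Ising interface in a square ($\kappa=3$).
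- The preprint [O2] proves that the near-critical FK-Ising interface converges to a massive SLE$_{16/3}$ whose drift has locally finite energy.

To our knowledge, Theorem 1 is new for every $q\neq2$. For $q=2$ it gives the Garban–Kupiainen conjecture in the square, for the entire curve and with all moments. It also shows that double points do not explain the dichotomy, since SLE$_\kappa$ has them for all $\kappa\in(4,40/7)$.

For $q=2$ the proof uses only published results. For other $q$ it uses recent preprints on the *critical* model, stated as (I4) and (I5) below. We do not prove uniqueness of the near-critical limit.

### The method

Write
$$\iota=\frac{3\kappa}8-1,\qquad y=2-\iota,\qquad d=1+\frac\kappa8 .$$
Here $1/y$ is the correlation-length exponent and $d$ is the dimension of SLE$_\kappa$. Note that $2y>d$ if and only if $\kappa<40/7$.

We adapt the idea of Cai, Li, Shiraishi and Xia [CLSX] for boosted loop-erased random walk. They remove the divergent, curve-independent part of the perturbation and charge the rest, scale by scale, to the boxes hit by the curve. An exponential tail for the number of such boxes then gives integrability.

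In their model a box of side $\varepsilon$ costs $\varepsilon^2$, so any dimension below two suffices. Here it costs $\varepsilon^y$ with $y\le d$, and the absolute costs are not summable. We construct local costs that are martingale differences along the curve. Scale $\varepsilon$ then contributes $\varepsilon^{y-d/2}$. This use of a sparse exploration is in the spirit of Schramm and Steif [SS]. Part (b) develops the counting of biased steps in [NW].

## 2. Inputs

We ignore integer parts. We write $\mathrm{Ann}(r,R)$ for the edges of $\Lambda_R$ not in $\Lambda_r$. We freely use FKG, the domain Markov property, and monotonicity in parameters and boundary conditions. Constants may depend on $q$ and $m_0$. Let $L(\theta)$ be the correlation length.

**(I1) Crossings.** Below $L(\theta)$, RSW estimates hold. Moreover, events in $\mathrm{Ann}(2r,R/2)$ have comparable probabilities under all conditionings off $\mathrm{Ann}(r,R)$ [DM, §2]. At $\theta=0$ and for $q<4$, quads of bounded extremal length are crossed with probability bounded below under any boundary conditions. In that case arms can also be extended to prescribed boundary arcs at constant cost [DMT].

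**(I2) Mixing rate** [DM, Theorem 1.6, §1.4, §2]. We have $\Delta_\theta(R)\asymp\Delta(R)$ for $R\le L(\theta)$, and $a(L(\theta))\asymp1/|\theta|$. At $\theta=0$, conditioning off $\Lambda_R$ changes the probability of an event in $\Lambda_r$ by at most $C\Delta(R)/\Delta(r)$. Also at $\theta=0$, for some $c_4>0$, four alternating arms cross $\mathrm{Ann}(r,R)$ with probability at most $C(r/R)^{c_4}\Delta(R)/\Delta(r)$.

**(I3) Flower domains** [DM, §3, Theorems 4.1 and 4.9]. A four-petal flower domain $\mathcal D$ on $\Lambda_R$ is a simply connected domain containing $\Lambda_R$. It is bounded by four paths, alternately open and dual-open, whose endpoints lie on $\partial\Lambda_R$ and are more than $R/2$ apart.

Let $R\le L(\theta)$ be large, and take any boundary conditions on $\Lambda_{4R}$. With probability at least $c$, an exploration of $\mathrm{Ann}(R,2R)$ finds such a domain, an analogous exterior domain on $\Lambda_{2R}$, and connections between corresponding petals. It reveals no edge of either domain.

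Let $\chi_r$ be the indicator of a horizontal crossing of $\Lambda_r$. Let $f=\chi_r$ with $4r<R$, or let $f$ be the state of an edge at the origin and $r=1$. Wiring the two open petals of $\mathcal D$ together increases the mean of $f$ by at least $c\Delta(R)/\Delta(r)$.

**(I4) Critical limit** [O1]. Critical Dobrushin interfaces converge to SLE$_\kappa$ in every bounded Jordan domain, under uniform approximation of the marked boundary. The nested loops in the plane converge to whole-plane CLE$_\kappa$.

**(I5) Exponent.** $\Delta(R)=R^{-\iota+o(1)}$. Liu, Wu and Zhuang [LWZ] derived this from convergence to CLE in a box, and [MR] derives it from the whole-plane limit. For $q=4$ see also [ADHLM].

For $q=2$, (I4) and (I5) can be replaced by [CDHKS] and the estimate $\Delta(R)\asymp1/R$ of [DM, Theorem 1.13].

**Lemma 2.** *Consider a random-cluster measure whose parameter equals $\theta$ on $\Lambda_{4R}$, with $R$ and $f$ as in (I3). Let $E$ be increasing. Suppose that, with probability at least $c_0$, the domain $\mathcal D$ is found and the configuration off $\mathcal D$ makes $E$ equivalent to a connection between the open petals inside $\mathcal D$. Then $\operatorname{Cov}(1_E,f)\ge c\,c_0\Delta(R)/\Delta(r)$.*

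*Proof.* Reveal $\mathcal D$ and then everything off it, one edge at a time. Each step moves the conditional means of $1_E$ and $f$ in the same direction. Their covariance is therefore at least the mean of the final conditional covariance, which is nonnegative by FKG.

Wiring the petals together tilts the measure in $\mathcal D$ by $q^{1_{\text{connection}}}$. So the resulting increase in the mean of $f$ is at most $(q-1)\operatorname{Cov}(1_{\text{connection}},f)$, under either wiring. Now apply (I3). ∎

**Lemma 3.** *There is $C$ such that, for each $\varepsilon\in(0,1)$ and all sufficiently large $N$,*
$$C^{-1}\varepsilon^y\le a(\varepsilon N)/a(N)\le C\varepsilon^y.\tag{2}$$
*Consequently, for every $\eta>0$ and $1\le r\le R$,*
$$c_\eta(r/R)^{y+\eta}\le a(r)/a(R)\le C_\eta(r/R)^{y-\eta}.\tag{3}$$

*Proof.* Work under the critical plane measure $\phi$, with $R\ge100r$. We claim that
$$\operatorname{Cov}(\chi_r,\chi_R)\asymp\Delta(R)/\Delta(r).$$
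The lower bound follows from Lemma 2 and RSW.

For the upper bound, telescope $\chi_r$ through its conditional means given $\omega$ off $\Lambda_u$, for $u=r,2r,4r,\dots$ up to $R/2$. The increment at scale $u$ is at most $C\Delta(u)/\Delta(r)$ and has mean zero given $\omega$ off $\Lambda_{u}$. It contributes to the covariance only when $\Lambda_u$ is pivotal for $\chi_R$, which requires four arms. By (I2), its contribution is at most $C(u/R)^{c_4}\Delta(R)/\Delta(r)$. The last conditional mean is within $C\Delta(R)/\Delta(r)$ of a constant. This proves the claim.

By RSW, square crossings are almost surely continuous functions of the limiting loops with their primal/dual colouring. Self-duality makes the global choice of colouring a fair coin. Thus $\operatorname{Cov}(\chi_{\varepsilon N},\chi_N)$ converges, by (I4).

The lower and upper limits of $\Delta(N)/\Delta(\varepsilon N)$ therefore differ by a factor bounded independently of $\varepsilon$. When $1/\varepsilon$ is an integer, telescoping along $N=\varepsilon^{-k}$ and using (I5) shows that $\varepsilon^\iota$ lies between them. Monotonicity of $\Delta$ gives (2) for all $\varepsilon$. Iterating (2) with one small $\varepsilon$ gives (3). ∎

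From now on $|\theta|\le m_0/a(N)$. By (I2) and (3), $L(\theta)\ge cN$, and $\Delta_\theta(R)\le C\Delta(R)$ for $R\le2N$.

## 3. Compensation and arm estimates

In Sections 3 and 4 we assume $2y>d$, that is, $\iota<1+(2-d)/2$. We can then fix $\alpha\in[0,2-d)$, with $\alpha=0$ if $q>2$, and $\beta$ such that
$$\iota<\beta<\min\{\iota+c_4,\ 1+\alpha/2\}.\tag{4}$$

Define three probabilities, each maximized over $\theta$ in the window and over conditionings outside the region concerned:

- $\pi_2(r,R)$ is the probability of an open and a dual crossing of $\mathrm{Ann}(r,R)$;
- $\pi_4(r,R)$ is the probability of four alternating crossings;
- $\pi_+(r,R)$ is the probability of an open crossing of the half-annulus with free base.

By duality, $\pi_+$ also bounds dual crossings next to a wired base. All three are submultiplicative.

**Proposition 4.** *For $1\le r\le R\le2N$,*
$$\pi_2(r,R)\le C(r/R)^\alpha,\quad \pi_+(r,R)\le C(r/R)^{\alpha/2},\quad \pi_4(r,R)\le C(r/R)^\beta.\tag{5}$$

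This is a stability statement in the style of Kesten [Ke]. We first derive consequences of (5), and then use them to prove (5) by induction on the scale.

### Cells and weights

Let $G$ be either $G_N$, with its wired arc contracted to one vertex, or a free rectangle of aspect ratio at most two. Let $\mu$ be the random-cluster measure on $G$.

A *cell* $B$ is a half-open dyadic square of side $u\ge1$ containing the midpoint of an edge of $G$. We identify it with the set of such edges. Let $B^+$ be the edge set of the concentric square of side $3u$, and put $S_B=\sum_{e\in B}\omega_e$. The cells of one size split into nine classes, within each of which the sets $B^+$ are disjoint.

Call $B$ *pivotal* for a function $F(\omega)$ if changing $\omega$ on $B^+$ can change $F$. This event depends only on $\omega$ off $B^+$. Ancestors of pivotal cells are pivotal.

Let $\Sigma\supset\partial G$ be a union of at most twelve axis-parallel segments. Unless stated otherwise, $\Sigma=\partial G$. Given a point $z$ and scales $u\le R$, let $\ell$ be the distance from $z$ to $\Sigma$ and $\rho$ its distance to the endpoints of the segments. Both are taken in the sup norm and truncated to $[u,R]$. Put
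$$w(z;u,R)=(u/\ell)^\beta(\ell/\rho)^{\alpha/2}.$$
Summing over a $u$-spaced grid in any square of side $R$ gives
$$\sum_z w(z;u,R)\le C(R/u)^{2-\beta}.\tag{6}$$
Indeed, take $u=1$. The points with $\rho\asymp v$ contribute at most $Cv^{1-\alpha/2}\sum_{k\le 2v}k^{\alpha/2-\beta}\le Cv^{2-\beta}$, by (4). Now sum over dyadic $v\le R$.

For a cell $B$ with side $u$ and centre $z$, let $\mathrm{Arm}(B,R)$ be the intersection of the following two events. Either is omitted if its annulus is empty.

1. There are four alternating arms around $z$ between radii $10u$ and $\ell/10$.
2. Around the nearest point of $\Sigma$, between radii $10\ell$ and $\rho/10$, there is an open arm if that segment is free, a dual arm if it is wired, and one of each if it is interior to $G$.

This event uses only edges off $B^+$ and within distance $R/8$ of $z$. Under (5), its probability is at most $Cw(z;u,R)$, whatever the configuration off the two annuli.

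**Lemma 5 (compensation).** *Let $Q$ be a cell of side $s$, and assume (5) for radii at most $s$. For any function $F(\omega)$, let $n_u$ count the cells of side $u$ in $Q$ that are pivotal for $F$. Then*
$$\big|\mu[S_Q\mid F]-\mu[S_Q]\big|\le Ca(s)+C\sum_{u\le s\ \mathrm{dyadic}}a(u)\,\mu[n_u\mid F].$$

*Proof.* For a cell $B$ of side $u\le s$, put $Y_B=\mu[S_B\mid\omega\text{ off }B^+]-\mu[S_B]$. We first show that
$$|Y_B|\le Ca(u).\tag{7}$$
Take $e\in B$, with $\ell,\rho$ truncated to $[1,u]$. The oscillation of $\mu[\omega_e\mid\omega\text{ off }B^+]$ is at most $C\Delta(\ell)$.

Suppose that $\rho>100\ell$ and that the nearest side is free; the wired case is dual. Consider the half-box of radius $\rho/10$ on that side, centred at the projection of $e$. Let $\phi^1$ and $\phi^0$ be its measures with the other three sides wired and free, respectively. They bound the conditional mean from above and below.

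Under $\phi^1$, reveal the cluster of the wired sides in the half-annulus with radii $10\ell$ and $\rho/10$. If it does not cross, the conditional mean of $\omega_e$ is at most $\phi^0[\omega_e]$. If it crosses, that mean is at most $\phi^0[\omega_e]+C\Delta(\ell)$. So in all cases the oscillation is at most
$$C\Delta(\ell)(\ell/\rho)^{\alpha/2}\le C\Delta(u)\,u^\beta\, w(e;1,u),$$
by (3) and $\beta>\iota$. Summing with (6) proves (7).

Put $D_B=\sum_{B'}Y_{B'}-Y_B$, where $B'$ runs over the children of $B$. For unit cells put $D_B=S_B-\mu[S_B]-Y_B$. Then
$$S_Q-\mu[S_Q]=Y_Q+\sum_{B\subset Q}D_B,\qquad |D_B|\le Ca(u),\qquad\mu[D_B\mid\omega\text{ off }B^+]=0.$$
For any function $g$, the variable $g(F)1_{\{B\text{ not pivotal}\}}$ is determined off $B^+$. Hence $\mu[D_B1_{\{B\text{ not pivotal}\}}\mid F]=0$, and the lemma follows. ∎

### Proof of Proposition 4

When $\alpha=0$, only $\pi_4$ needs attention. Fix a large $K$. Let $A$ be one of the three arm events between radii $2r$ and $Kr/2$, in the free box or half-box $G$ of radius $Kr$. By (I1), when $Kr\le cN$,
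$$\pi_\bullet(r,Kr)\le C_0\max_\theta\mu_\theta(A),$$
with $C_0$ independent of $K$. For $\pi_+$ this follows by inserting a dual half-circuit at each end.

Consider first $\theta=0$ and large $r$.

- The four-arm probability is $O(K^{-\beta'})$ for some $\beta'>\beta$, by (I2) and (3).
- The two-arm probability is $O(K^{d-2})$. Indeed, extending the arms to the two arcs of a Dobrushin square forces its interface to reach the inner box. Apply (I4) and the SLE one-point estimate [Be].
- The square of the half-box probability is at most a constant times the two-arm probability. To see this, require an open arm in the upper half-plane and then a dual arm in the lower one. Each has conditional probability at least the half-box probability.

We can therefore choose $K$, and then $r_0$, such that for $r\ge r_0$ the numbers $C_0\mu_0(A)$ are at most half of $K^{-\alpha}$, $K^{-\alpha/2}$ and $K^{-\beta}$, respectively.

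We show by induction that $\pi_2(r,Kr)$, $\pi_+(r,Kr)$ and $\pi_4(r,Kr)$ are bounded by these three powers for $r_0\le r\le\delta N$. Assume this for smaller $r$. Submultiplicativity gives (5) up to radius $8Kr$, with a constant depending only on $K$ and $r_0$.

Let $\Sigma$ consist of $\partial G$ and the boundary of the region defining $A$. A cell $B$ of side $u\le r$ that is pivotal for $1_A$ satisfies $\mathrm{Arm}(B,r)$. If condition 1 fails, $B^+$ affects no primal or dual connection outside that annulus. If condition 2 fails, a short open or dual path from the nearest segment to itself shields $B^+$. Crossings of the opposite colour cannot enter, and crossings of the same colour can be ended along this path.

Apply Lemma 5 to a cell containing $G$, and use (6) and (3). With $S=|\omega|$,
$$|\partial_\theta\mu_\theta(A)|=|\operatorname{Cov}(1_A,S)|\le C_{K,r_0}\sum_{u\le8Kr}a(u)(r/u)^{2-\beta}\le C'_{K,r_0}\,a(r),$$
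since $y>2-\beta$. Across the window, $\mu_\theta(A)$ therefore changes by at most $C'_{K,r_0}m_0\,a(r)/a(N)$. By (3), a small enough $\delta$ closes the induction. Submultiplicativity gives (5), since the scales above $\delta N$ cost only a constant. ∎

## 4. Absolute continuity

Now $G=G_N$. For a cell $Q$, let $\|X\|_Q$ be the least $t$ such that
$$\mu[e^{|X|/t}\mid\omega\text{ off }Q^+]\le2$$
for every outside configuration. This is a norm, and it decreases when $Q$ is replaced by an ancestor. Write $\|X\|$ for the unconditional version.

Put $H(A)=\log(e/\mu(A))$. Jensen's inequality gives
$$\mu[e^X]\le2\quad\Longrightarrow\quad\mu[X\mid A]\le H(A).\tag{8}$$

### Exponential box counts

**Lemma 6.** *Let $K\ge2$ be a power of two and $\lambda\ge1$. Consider cells of sides $uK^j$, $j\ge0$, and let $\widehat B$ be the next such ancestor of $B$. Suppose that events $E_B$ depend only on $\widehat B^+\setminus B^+$ and satisfy*
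$$\sum_{B:\widehat B=Q}\mu[E_B\mid\omega\text{ off }Q^+]\le\lambda .$$
*Set $V_B=1$ for cells of side $u$, and $V_Q=\sum_{\widehat B=Q}1_{E_B}V_B$. Then $\|V_Q\|_Q\le C_K(18\lambda)^j$ when $Q$ has side $uK^j$.*

*Proof.* Note that $V_Q$ depends only on $Q^+$. Put $\zeta=K^{-4}$ and $t_j=(18\lambda)^{-j}\log(1+\zeta)$. We prove by induction that $e^{t_jV_Q}$ has mean at most $1+\zeta$ given $\omega$ off $Q^+$. This is clear for $j=0$.

Let $B$ run over one of the nine classes in $Q$, and put $\xi_B=e^{t_{j-1}V_B}-1$. Then
$$\exp\Big(t_{j-1}\sum_B1_{E_B}V_B\Big)\le1+\sum_B1_{E_B}\xi_B+\sum_{|I|\ge2}\prod_{B\in I}\xi_B .$$
Condition successively off the disjoint sets $B^+$. The mean of the right side is at most $1+\lambda\zeta+(K^2\zeta)^2\le1+2\lambda\zeta$.

By convexity, the same bound holds for the mean of $e^{t_{j-1}V_Q/9}$. Finally, use $e^{x/(2\lambda)}-1\le(e^x-1)/(2\lambda)$. ∎

The interface $\gamma$ is generated by querying edges one at a time. Call $B$ *visited* if an edge of $B^+$ is queried, and let $v_s$ count the visited cells of side $s$.

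A visited cell of side $u$ has two arms between radii $10u$ and $\ell/10$, where $\ell$ is truncated to $[u,Ku]$. Its ancestors are also visited. Lemma 6 thus applies with $\lambda=CK\sum_{k\le K}k^{-\alpha}\le CK^{2-\alpha}$. By (4), $2-\alpha<2y$. Taking $K$ large, we obtain $D<2y$ such that
$$\|v_s\|\le C(N/s)^D,\qquad1\le s\le N.\tag{9}$$

### Local costs

The variables $D_B$ of Lemma 5 depend on distant connections, so revealing $B^+$ does not determine them. We remove this dependence by conditioning on more.

Call a vertex a *terminal* of $Q^+$ if it meets edges of $G$ both in and outside $Q^+$. Let $\Pi_Q$ be the partition of the terminals induced by open paths in $Q^+$. Define
$$\mathcal G_Q=\sigma(\Pi_Q,\ \omega\text{ off }Q^+),\qquad T_Q=\mu[S_Q\mid\mathcal G_Q]-\mu[S_Q].$$

The number of clusters is the number of terminal-free clusters of $\omega|_{Q^+}$, plus a $\mathcal G_Q$-measurable term. So the law of $\omega|_{Q^+}$ given $\mathcal G_Q$ depends only on $\Pi_Q$. Hence **$T_Q$ depends only on $\omega|_{Q^+}$**.

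Also $\mathcal G_Q\subset\mathcal G_{Q'}$ for a child $Q'$ of $Q$, because a path between terminals of $Q^+$ enters and leaves $Q'^+$ at terminals of $Q'^+$.

**Lemma 7.** *If $Q$ has side $s\le N$, then $\|T_Q\|_Q\le Ca(s)$. Moreover, for every $\eta>0$ and every event $A$ of positive probability,*
$$|\mu[T_Q\mid A]|\le a(s)\,(C_\eta+\eta H(A)).$$

*Proof.* Apply Lemma 5 with $F=(\Pi_Q,\omega\text{ off }Q^+)$. A pivotal cell $B\subset Q$ of side $u\le s/K$ satisfies $\mathrm{Arm}(B,Ku)$. Indeed, without four arms it affects no connection between terminals. Near a free side, without an open arm it is cut off from the terminals. Near a wired side, without a dual arm it is shielded by an open path attached to that side.

By (6), Lemma 6 applies with $\lambda=CK^{2-\beta}$. Take $K$ large, and cover $Q$ by at most $K^2$ cells of side $uK^j$. Since $y>2-\beta$, (3) gives
$$a(u)\|n_u\|_Q\le Ca(s)(u/s)^{c}$$
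for some $c>0$. Conditioning on $\mathcal G_Q$ does not increase $\|\cdot\|_Q$. Summing over $u$ proves the first claim.

For the second, the terms with $u<\delta s$ have total norm at most $C\delta^ca(s)$, and (8) applies to them. The other terms are at most $C_\delta a(s)$, because $n_u\le(s/u)^2$. ∎

Put $X_Q=\sum_{Q'}T_{Q'}-T_Q$, summing over children. For unit cells put $X_Q=S_Q-\mu[S_Q]-T_Q$. Then $X_Q$ depends only on $Q^+$, has mean zero given $\omega$ off $Q^+$, and satisfies $\|X_Q\|_Q\le Ca(s)$. Expanding the exponential gives
$$\mu[e^{tX_Q}\mid\omega\text{ off }Q^+]\le e^{Ct^2a(s)^2},\qquad|t|\le c/a(s).\tag{10}$$

**Lemma 8.** *For every event $A$ of positive probability determined by $\gamma$, and every dyadic $s\le N$,*
$$\Big|\sum_{Q\text{ of side }s}\mu[X_Q\mid A]\Big|\le Ca(s)(N/s)^{D/2}H(A).$$

*Proof.* Treat the nine classes separately. The event $A\cap\{Q\text{ not visited}\}$ is determined off $Q^+$, so unvisited cells contribute zero.

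Explore $\gamma$. Whenever it is about to query an edge of a new $Q^+$ in the class, reveal all of $Q^+$. The preceding history involves only edges off $Q^+$, and afterwards $X_Q$ is known. Iterating (10) gives
$$\mu\Big[\exp\Big(t\sum_{Q\text{ visited}}X_Q-Ct^2a(s)^2v_s\Big)\Big]\le1,$$
where the sum is over the class. By (8) and (9),
$$t\,\mu\Big[\sum_{Q\text{ visited}}X_Q\,\Big|\,A\Big]\le\big(1+Ct^2a(s)^2(N/s)^D\big)H(A).$$
Take $t=\pm c\,a(s)^{-1}(N/s)^{-D/2}$. ∎

### Proof of Theorem 1(a)

For a dyadic $s_0\asymp\delta N$,
$$S-\mu[S]=\sum_{\mathrm{side}(Q)\le s_0}X_Q+\sum_{\mathrm{side}(Q)=s_0}T_Q .$$
Condition on an event $A$ determined by $\gamma$. Since $D<2y$, Lemma 8 and (3) bound the mean of the first sum by $C\delta^ca(N)H(A)$ in absolute value.

The second sum has $O(\delta^{-2})$ terms. Choose $\delta$ small, and then apply Lemma 7 with a sufficiently small parameter. For every $\eta>0$ we obtain
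$$|\mu[S\mid A]-\mu[S]|\le a(N)\,(C_\eta+\eta H(A)).$$
Bounded values of $N$ are absorbed in $C_\eta$.

The left side equals $|\partial_\theta\log\mu_\theta(A)|$. Thus $h(m)=\log(e/\mathbb P_{N,m}(A))$ satisfies $|h'|\le C_\eta+\eta h$ on $[-m_0,m_0]$. Gronwall's inequality gives $h(m)\ge e^{-2\eta m_0}h(m')-2m_0C_\eta$, which is (1).

If $q>2$, then $2y>2$. Lemma 8 then holds for every event, with $D=2$: declare all cells visited and reveal them in a fixed order. This gives (1) for the full configuration.

Apply the portmanteau theorem to shrinking neighbourhoods of a closed set, and then use inner regularity. This passes (1) to the limits, in both directions between $\mathbb P_m$ and $\mathbb P_0=\mathrm{SLE}_\kappa$. The two laws are therefore equivalent.

If $g=d\mathbb P_m/d\mathbb P_0$, then $t\,\mathbb P_0(g>t)\le C\,\mathbb P_0(g>t)^{1-\varepsilon}$. Hence $\mathbb P_0(g>t)\le(C/t)^{1/\varepsilon}$, and $g$ has all moments. The other density is treated in the same way. ∎

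## 5. Singularity

Assume $2y\le d$, so $q<2$. By duality we may take $m>0$. We find about $\varepsilon^{-d}$ steps of the curve, each with a bias of at least $c\varepsilon^y$. These steps occupy a vanishing amount of capacity time, which settles the borderline case $2y=d$ as well.

Map the unit square to $\mathbb H$, sending the starting corner to $0$ and the target $b$ to $\infty$. Parametrize curves by capacity. Let $\Omega_t$ be the remaining domain and $f_t:\Omega_t\to\mathbb H$ the centred Loewner map. The wired boundary corresponds to $(-\infty,0)$. By (I1) and [KS], $\mathbb P_m$ is carried by Loewner curves, and curves and driving functions converge jointly along our subsequence.

We use four facts about $\mathbb P_0=\mathrm{SLE}_\kappa$.

- **(S1)** [Be, LR] In a simply connected domain, let $z$ have distance $r_0$ from the boundary and argument $\vartheta$ in the chordal chart. For $r\le r_0/10$, the curve comes within distance $r$ of $z$ with probability at most $C(\sin\vartheta)^{8/\kappa-1}(r/r_0)^{2-d}$.
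- **(S2)** [LR] Almost surely, every subarc has positive $d$-dimensional Minkowski content.
- **(S3)** [SW] The process $|f_t'(z)|^{\iota}(\operatorname{Im}f_t(z))^{\kappa/8}|f_t(z)|^{-1}$ is a local martingale.
- **(S4)** (SLE duality [Zh]) At a finite stopping time $\tau$, the left boundary is almost surely a simple arc. That is, $f_\tau^{-1}$ is injective on $(-\infty,0)$. We call such an initial segment *regular*.

### Good points

Let $\tau_z$ be the hitting time of the closed disc $\overline B(z,\varepsilon)$. If $\tau_z<\infty$ and $z\in\Omega_{\tau_z}$, put
$$\psi(w)=f_{\tau_z}^{-1}(|f_{\tau_z}(z)|\,w),\qquad\psi^{-1}(z)=e^{i\vartheta},\qquad V=\psi(\mathbb H\cap\{|w|<2\}).$$
Let $\sigma_z$ be the first time that the remaining curve, seen in this chart, hits $\{|w|=2\}$. Let $E_z$ be the event that it does so in $\{\operatorname{Re}w\ge0\}$. By symmetry, $\mathbb P_0(E_z\mid\mathcal F_{\tau_z})=1/2$.

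For each $\varepsilon$ we use finitely many points $z$. We perturb the radii $\varepsilon$ and $2$ slightly if necessary, which changes no estimate. Outside countable sets of radii, the stopped curves are $\mathbb P_m$-almost surely continuous functions of $\gamma$. Outside another countable set, $\gamma[0,\tau_z]$ generates the right-continuous field $\mathcal F_{\tau_z}$ up to $(\mathbb P_0+\mathbb P_m)$-null sets. This is because a monotone family of $\sigma$-fields in a separable probability space has only countably many discontinuities.

Given $\eta\in(0,1)$ and $J>1$, call $z$ *good* if $\tau_z<\infty$, $z\in\Omega_{\tau_z}$, and
$$\text{(i) }\sin\vartheta\ge\eta,\qquad\text{(ii) }V\subset B(z,J\varepsilon),\qquad\text{(iii) }\operatorname{Im}f_{\tau_z}(z)\le\varepsilon^{9/10}.$$
This event belongs to $\mathcal F_{\tau_z}$.

**Lemma 9.** *For every $\delta>0$ there are a compact square $\mathcal K\subset(0,1)^2$ and constants $\eta,J,c,C$ with the following property. For small $\varepsilon$, the number $n$ of good points in $\mathcal K\cap\frac\varepsilon{10}\mathbb Z^2$ satisfies*
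$$\mathbb E_0[n]\le C\varepsilon^{-d},\qquad\mathbb P_0(n\ge c\varepsilon^{-d})\ge1-\delta.$$

*Proof.* The first bound follows from (S1).

Call $z$ *close* if $\operatorname{dist}(z,\gamma)\le\varepsilon/10$. By (S2), we can choose $\mathcal K$ and $c$ so that there are at least $2c\varepsilon^{-d}$ close grid points with probability at least $1-\delta/2$. By Markov's inequality, it suffices to make $\mathbb P_0(z\text{ close but not good})$ an arbitrarily small multiple of $\varepsilon^{2-d}$.

*Condition (i).* Apply (S1) at times $0$ and $\tau_z$. The probability that $z$ is close and (i) fails is at most $C\eta^{8/\kappa-1}\varepsilon^{2-d}$. Fix $\eta$ small.

*Condition (iii).* By Koebe's theorem, the local martingale in (S3) is comparable at time $\tau_z$ to $\varepsilon^{-\iota}(\operatorname{Im}f_{\tau_z}(z))^{\kappa/2-2}\sin\vartheta$. Note that $\iota-(\kappa/2-2)=2-d$. By optional stopping, (i) holds and (iii) fails with probability at most $C_\eta\varepsilon^{2-d+(\kappa/2-2)/10}$.

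*Condition (ii).* Assume (i). Some arc $\mathcal C$ of $\partial B(z,J_0\varepsilon)\cap\Omega_{\tau_z}$ separates $z$ from $b$. By Beurling's estimate, Brownian motion from $z$ reaches $\mathcal C$ before $\partial\Omega_{\tau_z}$ with probability at most $CJ_0^{-1/2}$. The crosscut $\psi^{-1}(\mathcal C)$ has diameter at least $\eta$. If it met $\{|w|\le2\}$, that probability would be at least $c(\eta)$. So, for $J_0=J_0(\eta)$ large, $\mathcal C$ separates all of $V$ from $b$.

Let $\tau'$ be the hitting time of $\overline B(z,J_0\varepsilon)$. Both ends of $\mathcal C$ lie on $\gamma[\tau',\tau_z]$, so $\mathcal C\cup\gamma[\tau',\tau_z]$ encloses $V$. Hence (ii) holds unless $\gamma[\tau',\tau_z]$ leaves $B(z,J\varepsilon)$.

In that case the whole curve crosses the annulus with radii $J_0\varepsilon$ and $J\varepsilon$ four times. In the critical lattice model, visiting a box is determined by the edges outside it, and four crossings give four alternating arms. By (I1), (I2), (3), (I4) and (S1), the probability is at most $C(J_0/J)^\iota(J\varepsilon)^{2-d}$. Since $\iota>2-d$, it suffices to take $J$ large. ∎

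### The bias at a good point

Fix $z$ and $\varepsilon$. Consider discrete initial segments that converge, with their driving functions, to a regular segment $\gamma[0,\tau_z]$ satisfying (i). Define $\Omega_N,\psi_N,V_N$ from them as above. Then $\psi_N\to\psi$ locally uniformly in $\mathbb H$.

Let $\phi_{N,\theta}$ be the Dobrushin measure in $\Omega_N$. Let $E_N$ be the increasing event that an open path in $V_N$ joins the wired boundary to the image of the right quarter-circle. On $E_N$, the interface leaves $V_N$ through that quarter-circle.

The domains $\Omega_N$ need not converge as Jordan domains, so the next lemma is not immediate from (I4).

**Lemma 10.** $\liminf_N\phi_{N,0}(E_N)\ge1/2$.

*Proof.* We may pass to subsequences of one that attains the lower limit.

*Step 1: a Jordan comparison domain.* For small $h>0$ let
$$R_h=\{h<|w|<1/h,\ h<\arg w<\pi\}.$$
By regularity, $\psi$ is continuous and injective on $\overline{R_{h/2}}$. Extend this restriction to a homeomorphism of the plane by the Schoenflies theorem, and use it as a chart.

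Let $U$ be the image of $\{h<|w|<1/h,\ h<\arg w<\pi+h'\}$. Wire its side $\arg w=\pi+h'$ and leave the rest free. Let $U_N$ be uniform lattice approximations of this Jordan domain.

Let $E'$ be the event that an open path runs from the wired side to $\{|w|>2+h\}$ within
$$\{|w|<2-h\}\cup\{\arg w<\pi/2-h\}.\tag{11}$$
If the interface follows such a route, its left side supplies the path. Use (I4), the continuity of SLE under uniform convergence of Jordan boundaries, and reflection symmetry in $\mathbb H$. The critical probability of $E'$ is at least $1/2-o(1)$ as $N\to\infty$, then $h'\to0$, then $h\to0$.

*Step 2: boundary convergence off a finite set.* Fix $\delta>0$. Since the slits converge uniformly, the number of disjoint real intervals on which $\psi_N$ oscillates by more than $\delta/4$ is bounded in $N$.

Select, one after another, subsequences along which such intervals shrink to a new point. The selection stops after finitely many points $u_i$. Every other real point then has a neighbourhood on which the oscillation is eventually at most $\delta/4$. The Poisson formula and interior convergence give $|\psi_N-\psi|\le\delta$ for large $N$ on each compact subset of $\overline{\mathbb H}\setminus\{u_i\}$.

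*Step 3: comparison.* Remove half-discs of a small radius $r$ around the $u_i$ from $R_{h/2}$, and call the result $R$. Let $I_N$ be the image under $\psi_N$ of its indented base.

Take $\delta$ small in terms of $h,h'$. Then $\psi_N(R)$ misses the wired side of $U_N$, and its boundary meets $U_N$ only along $I_N$. Thus $W_N=U_N\cap\psi_N(R)$ is bounded by parts of $I_N$ and of the free boundary of $U_N$.

Let $\nu$ be the critical measure on $W_N$, wired on $I_N$ and free elsewhere. It dominates the restriction of the measure in $U_N$. A path realizing $E'$, stopped on reaching its target, ends in $W_N$. So with $\nu$-probability at least $1/2-o(1)$, an open path in $W_N$ joins $I_N$ to $\{|w|>2+h\}$ within (11). On $W_N$, the map $\psi_N^{-1}$ is uniformly close to the chart. The path therefore starts in the $\psi_N$-image of $\{|w|<2-h/2\}$ and leaves $V_N$ through the right quarter-circle.

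Finally, take $r\ll r'\ll h$. Around the $u_i$ on the base, consider disjoint conformal half-annuli with radii $r$ and $r'$. By (I1), with $\phi_{N,0}$-probability tending to one as $r/r'\to0$, each contains an open crosscut attached to the wired boundary at both ends.

Condition on the innermost such crosscuts, and declare the edges behind them open. The resulting configuration dominates $\nu$ on $W_N$. A path as above in this configuration yields $E_N$ in the original one: follow the last crosscut it meets, if any, to the wired boundary. ∎

**Lemma 11.** *There is $c=c(\eta,m)>0$ such that, for small $\varepsilon$,*
$$\mathbb P_m(E_z\mid\mathcal F_{\tau_z})\ge\tfrac12+c\varepsilon^y$$
*almost surely on the event that $z$ is good and $\gamma[0,\tau_z]$ is regular.*

*Proof.* Consider a sequence of segments as above, and put $\theta=m/a(N)$. Let $B$ be the lattice box around $z$ of radius $r=c_1\varepsilon N$. By Koebe's theorem, we can choose $c_1(\eta)$ so that $\psi_N^{-1}(10B)$ lies within $\eta/10$ of $e^{i\vartheta}$.

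For $0\le t\le\theta$, let $\mu_t$ have parameter $t$ in $B$ and $0$ elsewhere in $\Omega_N$. By monotonicity,
$$\phi_{N,\theta}(E_N)-\phi_{N,0}(E_N)\ge\int_0^\theta\sum_{e\in B}\operatorname{Cov}_{\mu_t}(1_{E_N},\omega_e)\,dt,$$
and every covariance is nonnegative.

For $e\in\frac12B$, explore the flower domains of (I3) around $e$ at scale $r/20$. Join the exterior petals, in cyclic order, to the images of $(-2,0)$, $(0,2)$, the right quarter-circle and the left quarter-circle. Use open, dual, open and dual paths, respectively.

These paths can be placed in disjoint corridors in $V_N$ whose extremal lengths are bounded in terms of $\eta$. Inside $10B$, RSW applies, since $\mu_t$ lies between two homogeneous measures with correlation length at least $cN$. Outside $B$ the measure is critical, so the quad estimate in (I1) applies up to the rough boundary. Gluing by FKG, all four connections occur with probability at least $c(\eta)$.

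On this event, $E_N$ is equivalent to the connection of the inner open petals. Lemma 2 gives $\operatorname{Cov}_{\mu_t}(1_{E_N},\omega_e)\ge c\Delta(r)$. The integral is therefore at least $cm\,a(r)/a(N)$. By (2) and Lemma 10,
$$\liminf_N\phi_{N,\theta}(E_N)\ge\tfrac12+c\varepsilon^y.\tag{12}$$

Now couple the discrete interfaces with their limit so that they converge almost surely. By [KS], we may include their continuations in the charts $\psi_N^{-1}$. Our choice of radii gives $\limsup_N1_{E_N}\le1_{E_z}$.

Let $g\ge0$ be a bounded continuous function of the stopped curve. The domain Markov property, Fatou's lemma and (12) give
$$\mathbb E_m[g1_{E_z}]\ge(\tfrac12+c\varepsilon^y)\,\mathbb E_m[g1_{\{\text{good and regular}\}}].$$
This proves the lemma. ∎

### Proof of Theorem 1(b)

Let $Z_t$ be the density on $\mathcal F_t$ of the absolutely continuous part of $\mathbb P_m$ with respect to $\mathbb P_0$. It is a nonnegative càdlàg $\mathbb P_0$-supermartingale. It gives the corresponding densities at stopping times and at $t=\infty$ [JS, Chapters III–IV].

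Write $Z=M-A$, where $A$ is increasing with $\mathbb E_0A_\infty\le1$ and $M\ge0$ is a local martingale. Under $\mathbb P_0$ the filtration is Brownian. Hence $M$ is continuous, and $\langle M\rangle$ is absolutely continuous in time.

Suppose that the laws are not singular, so that $\mathbb P_0(Z_\infty>0)>0$. A nonnegative supermartingale with positive limit has positive infimum. We can therefore choose $k>1$ and $\delta>0$ such that, with $T=\inf\{t:M_t\ge k\}$,
$$\mathbb P_0\big(\inf_tZ_t\ge1/k,\ T=\infty\big)\ge2\delta.\tag{13}$$
Apply Lemma 9 with this $\delta$.

Fix a grid point $z$, and write $\tau=\tau_z$ and $\sigma=\sigma_z$. Let $F\in\mathcal F_\tau$ be an event on which $z$ is good. Remove from $F$ a $\mathbb P_0$-null set that contains the irregular segments, which is possible by (S4), and carries the singular part of $\mathbb P_m|_{\mathcal F_\tau}$. Lemma 11 gives
$$\mathbb E_0[Z_\sigma1_{F\setminus E_z}]\le\mathbb P_m(F\setminus E_z)\le(\tfrac12-c\varepsilon^y)\,\mathbb E_0[Z_\tau1_F].$$
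Since $\mathbb P_0(E_z\mid\mathcal F_\tau)=1/2$, it follows that
$$c\varepsilon^yZ_\tau\le\mathbb E_0[(Z_\tau-Z_\sigma)^+\mid\mathcal F_\tau]\quad\text{when $z$ is good}.\tag{14}$$
On $\{\tau<T\}$, because $M\ge0$,
$$(Z_\tau-Z_\sigma)^+\le A_\sigma-A_\tau+k1_{\{T\le\sigma\}}+|M_{\sigma\wedge T}-M_\tau|.$$

By (ii), each time lies in at most $CJ^2$ of the intervals $[\tau_z,\sigma_z]$ with $z$ good. Let $\mathcal I_\varepsilon$ be their union. By (i) and (iii), each has length at most $C|f_{\tau_z}(z)|^2\le C_\eta\varepsilon^{9/5}$. Since $d<7/4$,
$$\mathbb E_0|\mathcal I_\varepsilon|\le C\varepsilon^{9/5-d}\to0.\tag{15}$$

Sum (14) over the good points with $\tau_z<T$ and take expectations. By (13) and Lemma 9, the left side is at least $c\varepsilon^{y-d}$. The bounded overlap and the Cauchy–Schwarz inequality then give
$$c\varepsilon^{y-d}\le C+C\varepsilon^{-d/2}\Big(\mathbb E_0\int_{\mathcal I_\varepsilon\cap[0,T]}d\langle M\rangle_t\Big)^{1/2}.$$
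The density of $\langle M\rangle$ on $[0,T]$ is integrable for $\mathbb P_0\otimes dt$, since $\mathbb E_0\langle M\rangle_T\le k^2$. By (15), the last expectation tends to zero.

Hence $\varepsilon^{y-d/2}\to0$ as $\varepsilon\to0$, contradicting $2y\le d$. ∎
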